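\documentclass[letterpaper,11pt]{amsart}
\usepackage[left=1in,right=1in,top=.75in,bottom=.75in]{geometry}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\newtheorem{coro}{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\fK}{\mathfrak{K}}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\tY}{\widetilde{Y}}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\mhom}{\mu hom}
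\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Perf}{\operatorname{Perf}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\MS}{\operatorname{SS}}
\newcommand{\CC}{\operatorname{CC}}

\begin{document}

\title{The Index of Contact Transformations for Large Fundamental Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\varphi$ be a contact transformation between the cosphere bundles of closed, connected manifolds $X$ and $Y$ of dimension at least three. Assuming only that $\pi_1(X)$ is not virtually cyclic, we prove that gluing the two codisc bundles along $\varphi$ gives a manifold with vanishing Pontryagin numbers. It follows that the elliptic Fourier integral operators which quantize $\varphi$ have index zero. This answers a question of Weinstein for all such manifolds.
\end{abstract}

\maketitle

\section{Introduction}

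Let $X$ and $Y$ be closed, connected manifolds of dimension $n$. A {\bf contact transformation} is a diffeomorphism $\varphi\colon S^*X\to S^*Y$ of cosphere bundles that preserves the co-oriented contact structures. Equivalently, it is a homogeneous symplectomorphism from $T^*X\smallsetminus X$ to $T^*Y\smallsetminus Y$. Such a map is quantized by elliptic Fourier integral operators $L^2(X)\to L^2(Y)$. These are Fredholm, and for $n\geq 3$ they all have the same index $\ind\varphi$, the {\bf index} of $\varphi$. (When $X=Y$ it is also called the contact degree.) For example, cotangent lifts of diffeomorphisms and time-$t$ maps of geodesic flows have index zero.

In \cite{we1}, Weinstein uses these operators to compare the spectra of manifolds with symplectically equivalent geodesic flows. He asks whether $\varphi$ can be quantized by a unitary operator, and shows that this is possible exactly when $\ind \varphi=0$; see also \cite{we2}. A formula for the index, conjectured by Atiyah and Weinstein, was proved by Epstein and Melrose for $X=Y$ \cite{em}, and in general by Leichtnam, Nest and Tsygan \cite{lnt} and by Epstein \cite{ep}; see also \cite{bltw}. Define the {\bf glued manifold} of $\varphi$ to be
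$$W=D^*X\cup_\varphi(-D^*Y).$$
It has a spin$^c$ structure which restricts to the canonical one on each codisc bundle. If $c$ is its first Chern class, then
\begin{equation}\label{AW}
\ind\varphi=\pm\big\langle e^{c/2}\widehat{A}(W),[W]\big\rangle .
\end{equation}
This formula does not tell us whether the index is ever non-zero. It vanishes for oriented surfaces \cite[Theorem 14]{ep}, and for reasons of degree when $n\geq3$ is odd. On other contact manifolds the contact degree, also studied in \cite{ze}, can be non-zero \cite{fam}. For cosphere bundles in higher even dimensions, the problem is listed as open in \cite{fam}, even for $X=Y$. The purpose of this paper is to solve it whenever the fundamental group is not virtually cyclic.

We will work with sheaves in place of operators. To $\varphi$ we associate a constructible sheaf $K$ on $X\times Y$. Its sheaf of microlocal endomorphisms satisfies Poincar\'e duality. It behaves like a third filling of the cosphere bundle, which maps to both $X$ and $Y$ with acyclic fibers. By computing the $L$-class of this filling in two ways, we show that the Pontryagin classes of $W$ come from $X$, whose dimension is too small to support a non-zero Pontryagin number of $W$.

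\begin{maintheorem}\label{main}
Let $X$ and $Y$ be closed, connected manifolds of dimension $n\geq3$, and let $\varphi\colon S^*X\to S^*Y$ be a contact transformation. If $\pi_1(X)$ is not virtually cyclic, then every Pontryagin number of the glued manifold $W$ vanishes.
\end{maintheorem}

\begin{proof}
If $n$ is odd, then $W$ has no Pontryagin numbers, so assume that $n\geq4$. The fibers of $S^*X\to X$ and $S^*Y\to Y$ are simply connected, and so $X$, $Y$, $S^*X$ and $W$ have the same fundamental group. Pontryagin numbers are multiplicative under finite covers. Hence, we may assume that $X$ and $Y$ are oriented.

Fix real analytic structures on $X$ and $Y$. The graph of $\varphi$ is a Legendrian submanifold
$$\Lambda=\{(x,y,-\xi,\eta)\mid \varphi(x,\xi)=(y,\eta)\}/\R_{>0}\ \subset\ S^*(X\times Y).$$
Every nearby Legendrian is the graph of a contact transformation isotopic to $\varphi$, and so has the same glued manifold. The front projection is finite-to-one for an open, dense set of Legendrians \cite{agv}, and Legendrians can be approximated by analytic ones \cite[Chapter 6]{ce}. Hence, we may assume that $\Lambda$ is analytic and that $\Lambda\to X\times Y$ is finite-to-one.

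By Theorem~\ref{quant}, $\varphi$ has a sheaf quantization. The claim now follows from Proposition~\ref{glue}.
\end{proof}

\begin{coro}\label{maincor}
Under the assumptions of Theorem~\ref{main}, $\ind\varphi=0$. In particular, $\varphi$ is quantized by a unitary Fourier integral operator.
\end{coro}

\begin{proof}
The first Chern classes of $D^*X$ and $D^*Y$ are torsion. By the Gysin sequence, $H^1(X)\to H^1(S^*X)$ is an isomorphism; see \cite[Lemma 3.1]{lt}. Therefore, the Mayer--Vietoris sequence implies that $c$ is torsion. By \eqref{AW}, the index is the $\widehat A$-genus of $W$ up to sign, and this vanishes by Theorem~\ref{main}. The last claim follows from \cite{we1}.
\end{proof}

\begin{remark}
Corollary~\ref{maincor} applies, for example, to every aspherical manifold, and to the product of any closed, connected manifold with a surface of positive genus. It makes no assumption on the Pontryagin classes or the higher homotopy groups of $X$.
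\end{remark}

\begin{remark}
We do not answer Weinstein's question when $\pi_1(X)$ is virtually cyclic, and in particular when $X$ is simply connected. The assumption on $\pi_1(X)$ is only used to construct the sheaf $K$. Proposition~\ref{glue} holds for every fundamental group.
\end{remark}

\section{Microlocal sheaves}

In this section, we collect the facts that we need about sheaves with Legendrian microsupport. Our basic reference is \cite{ks}; see \cite{rs} for unbounded complexes.

A {\bf sheaf} on an analytic manifold $M$ is an object of the derived $\infty$-category of sheaves of $\Q$-vector spaces. All functors are derived, $\Hom$ is the mapping complex, degrees are cohomological, and $\bD$ is Verdier duality. {\bf Constructible} means $\R$-constructible, with perfect stalks. We write $\MS(F)\subset T^*M$ for the microsupport of $F$, and $\MS^\infty(F)\subset S^*M$ for its part at infinity. A {\bf local system} is a sheaf with $\MS^\infty(F)=\emptyset$.

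Every sheaf determines a {\bf microsheaf} on $S^*M$, and morphisms of microsheaves are computed by $\mhom$. A microsheaf $A$ along a Legendrian $\Lambda$ is {\bf simple} if $\Q_\Lambda\to\mhom(A,A)$ is an isomorphism. Locally, simple microsheaves exist and are unique up to tensoring with a shifted line. Thus the obstruction to global existence lies in $H^1(\Lambda;\Z)\oplus H^2(\Lambda;\Q^\times)$ \cite[Part 10]{gu}. If it is pulled back from $M$, we can cancel it by using {\bf twisted} sheaves, that is, sections of the corresponding locally constant sheaf of categories on $M$. All local constructions apply to twisted sheaves, and tensor products of sheaves with opposite twists are untwisted.

\begin{lemma}\label{local}
Let $\Lambda\subset S^*M$ be a compact analytic Legendrian whose projection to $M$ is finite-to-one, and let $\lambda_1,\dots,\lambda_r$ be its points over $x\in M$. There are germs $E_1,\dots,E_r$ of constructible sheaves at $x$, where $E_i$ is simple and $\MS^\infty(E_i)$ is the germ of $\Lambda$ at $\lambda_i$, such that
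$$\sHom(E_i,F)_x=\mhom(E_i,F)_{\lambda_i}\quad\mbox{for every sheaf } F.$$
If $\MS^\infty(F)\subset\Lambda$ and these complexes are perfect, then the cone of $\bigoplus_i E_i\otimes\sHom(E_i,F)_x\to F$ is constant near $x$.
\end{lemma}

\begin{proof}
Simple germs with the required microsupport exist by \cite[Section 10.2]{gu}. After modifying them by constant sheaves, we may assume that their costalks at $x$ vanish. Then they are constructible and $\sHom(E_i,\Q)_x=0$. The first claim now follows from Sato's triangle, which says that the cone of $\sHom(E_i,\Q)\otimes F\to\sHom(E_i,F)$ is the pushforward of $\mhom(E_i,F)$ from $S^*M$. The map in the second claim is a microlocal isomorphism at each $\lambda_i$, and so its cone has no microsupport at infinity near $x$.
\end{proof}

By \cite{gks}, a contact isotopy carries a sheaf $F$ through a {\bf family} $F_s$. This is a sheaf on the product of $M$ with an interval whose microsupport is the trace of the isotopy, and it is determined by any one slice. If the isotopy is non-negative, there are {\bf continuation maps} $F_s\to F_{s'}$ for $s\leq s'$. The next theorem combines Guillermou's doubling construction \cite[Part 11]{gu} (see also \cite{ns}) with the Sato--Sabloff sequence of Kuo and Li \cite[Section 4]{kl}.

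\begin{theorem}[Guillermou; Kuo and Li]\label{double}
Let $A$ be a simple microsheaf along a compact analytic Legendrian $\Lambda$, and let $A_s$ and $\Lambda_s$ be their images under a positive analytic contact flow. For some $\epsilon>0$ there is a family $w_s(A)$, $0<s\leq\epsilon$, of compactly supported constructible sheaves with $\MS^\infty(w_s(A))=\Lambda\sqcup\Lambda_s$ and microsheaves $A$ and $A_s[-1]$. It is obtained locally as the fiber of the continuation map of a sheaf representing $A$. Moreover, the following hold for sufficiently small $\delta>0$.
\begin{itemize}
\item[(a)] Let $\Lambda$ be a union of components of $\MS^\infty(F)$, and let $A$ be the microsheaf of $F$ along $\Lambda$. If $F\to F_\delta$ is the continuation map of an isotopy which moves $\Lambda$ by the flow and fixes the other components, then its fiber is $w_\delta(A)$.
\item[(b)] If $\MS^\infty(F')$ is a subanalytic Legendrian, then $\Hom(w_\delta(A),F')=\Gamma(\Lambda;\mhom(A,F'))$, and $\Hom(w_s(A),F')\to\Hom(w_{s-\delta}(A),F')$ is an isomorphism.
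\end{itemize}
Here $\delta$ depends on $F$, $F'$ and $s$.
\end{theorem}

We call $w_s(A)$ the {\bf double} of $A$, and we set $w_0(A)=0$.

\begin{lemma}\label{slab}
Let $F'$ be as in Theorem~\ref{double}(b), and let $0\leq s'<s\leq\epsilon$. The fiber of
$$\Hom(w_s(A),F')\to\Hom(w_{s'}(A),F')$$
is a finite iterated extension of complexes $\Gamma(\Lambda_t;\mhom(A_t,F'))$ with $s'\leq t<s$.
\end{lemma}

\begin{proof}
By (a), the cone of $w_t(A)\to w_{t+\delta}(A)$ is $w_\delta(A_t)$. Hence, by (b), each $t$ has a neighborhood on which $\Hom(w_\bullet(A),F')$ changes only immediately after $t$, and there it changes by $\Gamma(\Lambda_t;\mhom(A_t,F'))$. The claim follows from the compactness of $[s',s]$.
\end{proof}

\section{Sheaf quantizations}

In this section, we construct the sheaf $K$. For the rest of the paper, $X$ and $Y$ are oriented, and the graph $\Lambda$ of $\varphi$ is analytic with finite-to-one projection to $M=X\times Y$. Let $p_X$ and $p_Y$ be the projections from $M$. A {\bf sheaf quantization} of $\varphi$ is a constructible sheaf $K$ on $M$, simple along $\MS^\infty(K)=\Lambda$, such that the unit maps
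\begin{equation}\label{units}
\Q_X\to p_{X*}\sHom(K,K)\quad\mbox{and}\quad \Q_Y\to p_{Y*}\sHom(K,K)
\end{equation}
are isomorphisms.

\begin{theorem}\label{quant}
If $n\geq4$ and $\pi=\pi_1(X)$ is not virtually cyclic, then $\varphi$ has a sheaf quantization.
\end{theorem}

We begin with the double of a microsheaf along $\Lambda$, and push its second half to infinity by the geodesic flow, as in \cite{gu,ku}. The two halves meet at closed geodesics, but the resulting obstructions vanish for reasons of degree. This is a sheaf version of the index positivity used in symplectic homology \cite{co}.

Let $\tX$ and $\tY$ be the universal covers, and let $\tM=(\tX\times\tY)/\pi$. Then $\Lambda$ lifts to a compact Legendrian in $S^*\tM$. We regard sheaves on $\tM$ as equivariant sheaves on $\tX\times\tY$, and write $F|_x$ for the restriction to $\{x\}\times\tY$. These restrictions are non-characteristic for all of the sheaves below.

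Since $n\geq 4$, the map $\Lambda\to Y$ is $3$-connected. Hence, after twisting by a class pulled back from $Y$, there is a simple microsheaf $\fK$ along $\Lambda$. Let $\mu\colon\pi\to\Z$ be the degree one part of the twist. It is trivial on $\tY$, so cohomological degrees make sense on $\tX\times\tY$, but $\gamma\in\pi$ shifts them by $\mu(\gamma)$.

Fix an analytic metric on $X$, and let $G_t$ be the kernel on $\tX\times\tX$ which quantizes the geodesic flow \cite{gks}. Thus $G_s\circ G_t=G_{s+t}$, and for small $\delta>0$,
$$G_\delta=\Q_{\{\operatorname{dist}<\delta\}}[n]\quad\mbox{and}\quad G_{-\delta}=\Q_{\{\operatorname{dist}\leq\delta\}}.$$
In particular, if $t\geq0$, then $G_{-t}$ lies in degrees $\geq0$, and convolution with $G_t$ preserves upper bounds on degrees. Convolution in the $\tX$ variable carries $\Lambda$ and $\fK$ to $\Lambda_t$ and $\fK_t$ by a flow which is positive near $\bigcup_t\Lambda_t$. Call $t>0$ a {\bf period} if $\Lambda_t$ meets $\Lambda$, that is, if $\tX$ has a closed geodesic of length $t$. Since the metric is analytic, the periods are discrete.

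\begin{lemma}\label{degree}
If $t>0$, then $\mhom(\fK_t,\fK)$ and $\mhom(\fK_t|_x,\fK|_{x'})$ lie in degrees $\geq n-1$ for all $x,x'\in\tX$.
\end{lemma}

\begin{proof}
The claim is local. Convolution in the second variable with a local representative of $\fK$ is a quantized contact transformation, and so preserves $\mhom$ \cite[Theorem 7.2.1]{ks}. It takes $G_t$ to $\fK_t$ and $G_0$ to $\fK$. Thus it is enough to consider $\mhom(G_t,G_0)\cong\mhom(G_\delta,G_{\delta-t})$, where $0<\delta<t$ is small. Along its microsupport, $G_\delta$ is microlocally isomorphic to $\Q_N[n-1]$, where $N$ is the hypersurface $\{\operatorname{dist}=\delta\}$. The stalks of $\mhom(\Q_N,G_{\delta-t})$ are colimits of local cohomology groups of $G_{\delta-t}$ \cite[Section 4.3]{ks}, and so lie in degrees $\geq0$. This proves the first claim. The second is proved in the same way, with $N$ the sphere of radius $\delta$ around $x$.
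\end{proof}

\begin{prop}\label{plus}
There is a twisted sheaf $K^+$ on $\tM$, with $\MS^\infty(K^+)=\Lambda$ and microsheaf $\fK$, such that the following hold.
\begin{itemize}
\item[(i)] The restriction of $K^+$ to each $\tX\times\{y\}$ is bounded above.
\item[(ii)] $\Gamma_c(\tY;K^+|_x\otimes V)=0$ for every $x$ and every local system $V$ on $\tY$ with the opposite twist.
\item[(iii)] Let $K'$ be any twisted sheaf with $\MS^\infty(K')=\Lambda$ and microsheaf $\fK$. Then some map $K^+\to K'$ induces the identity of $\fK$. Moreover, $\Hom(K^+|_x,K'|_{x'})$ lies in degrees $\geq n-1$ for all $x\neq x'$.
\end{itemize}
\end{prop}

\begin{proof}
Let $w_s=w_s(\fK)$ for $0<s\leq\epsilon$, where $\epsilon$ is less than the injectivity radius. Since doubles are constructed locally, $G_aw_s$ is the double of $\fK_a$, and its restriction to $\{x\}\times\tY$ is the double of $\fK_a|_x$. Lemma~\ref{slab} applies to both families, with the same $\epsilon$ for all $a$.

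We first construct a sheaf $\cF$ on $\tM\times(0,\infty)$, with slices $F_t$. Its microsupport at infinity will be the union of the traces of the constant isotopy $\Lambda$ and of the isotopy $\Lambda_t$, with microsheaves $\fK$ and $\fK_t[-1]$. These two traces are disjoint, because the $dt$ component vanishes on the first and nowhere on the second. For $t<\epsilon$, let $F_t=w_t$.

Assume that $\cF$ is defined for $t<T$, and choose $a\in(T-\epsilon/2,T)$ which is not a period. For small $\delta$, Theorem~\ref{double}(a) gives a triangle
\begin{equation}\label{step}
F_a\to F_{a+\delta}\to G_aw_\delta\overset{\kappa}\longrightarrow F_a[1],
\end{equation}
where $\kappa$ is a microlocal isomorphism along $\Lambda_a$. If $a<t<a+\epsilon$, then $\Lambda_t$ is disjoint from $\Lambda_a$. Hence, $\mhom(\fK_t,F_a[1])=\mhom(\fK_t,\fK)[1]$, which lies in degrees $\geq n-2\geq2$ by Lemma~\ref{degree}. By Lemma~\ref{slab}, $\kappa$ extends to a map $G_aw_\epsilon\to F_a[1]$.

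Composing with the continuation maps, we get a map from the family $G_aw_{t-a}$, $a<t<a+\epsilon$, to the constant family $F_a[1]$. It is a microlocal isomorphism along the trace of the constant isotopy $\Lambda_a$, so its fiber has the required microsupport and microsheaves. By \eqref{step}, this fiber agrees with $\cF$ for $t$ slightly larger than $a$. Gluing there defines $\cF$ for $t<a+\epsilon$. By induction, we obtain $\cF$ and a sequence $0=a_0<a_1<\cdots$, with $\epsilon/2<a_{i+1}-a_i<\epsilon$, such that
\begin{equation}\label{filtration}
\operatorname{cone}(F_{a_i}\to F_{a_{i+1}})=G_{a_i}w_{a_{i+1}-a_i},\qquad F_0=0.
\end{equation}

Let $K^+=\operatorname{colim}_tF_t$. Up to a shift, this is the proper pushforward of $\cF$ to $\tM$. Fix $a>0$ which is not a period. The cone of $F_a\to K^+$ is, in the same way, the pushforward of the sheaf on $\tM\times(a,\infty)$ with slices $\operatorname{cone}(F_a\to F_t)$. This sheaf is microsupported on the traces of $\Lambda_a$ and $\Lambda_t$. Identify $(a,\infty)$ with $\R$ by a map which is a translation near $+\infty$. By \cite[Theorem 1.16]{gs}, every covector in the microsupport of the pushforward is a limit of covectors upstairs whose $\R$ components tend to zero. On the trace of $\Lambda_t$, the $dt$ component is $\pm|\xi|$, and $|\xi|$ is comparable to $|\eta|$. So a non-zero limit from this trace can only occur as $t\to a$. Hence, the cone of $F_a\to K^+$ is microsupported in $\Lambda_a$. Since this holds for every such $a$, we see that $\MS^\infty(K^+)=\Lambda$ and that the microsheaf of $K^+$ is $\fK$.

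The sheaves $w_s$ with $\epsilon/2\leq s\leq\epsilon$ are uniformly bounded on $\tX\times\{y\}$. Since $G_a$ preserves upper bounds, (i) follows from \eqref{filtration}. The complex in (ii) has dual $\Hom(K^+|_x,\bD V)$, which vanishes by \eqref{filtration} and Lemma~\ref{slab}.

Finally, by \eqref{filtration} and Lemmas~\ref{slab} and~\ref{degree}, the fiber of
$$\Hom(K^+,K')\to\Hom(w_\delta,K')=\Gamma(\Lambda;\Q)$$
is a limit of complexes in degrees $\geq n-1$. Hence, $1\in H^0(\Lambda)$ lifts. The same argument on $\tY$ proves the last claim, because the term with $t=0$ vanishes when $x\neq x'$.
\end{proof}

The stalks of $K^+$ usually have infinite rank. To correct this, we use the space $\mathcal E$ of ends of $\tX$.

\begin{lemma}\label{ends}
If $\pi$ is not virtually cyclic, then $\mathcal E$ is not empty, and every $\pi$-invariant, locally constant function on $\mathcal E$ is constant.
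\end{lemma}

\begin{proof}
By Hopf's theorem on ends, $\mathcal E$ has either one point or at least three. In the latter case, choose a compact, connected set $C\subset\tX$ whose complement has at least three unbounded components, such that the function takes a single value on the ends of each. Let $U$ be one of these components, with value $v$, and translate $C$ into $U$. Since $\tX\smallsetminus U$ is connected, all but one of the components of the complement of the translate lie in $U$. By invariance, all but at most one of the unbounded components of $\tX\smallsetminus C$ have value $v$. Since there are at least three, this cannot hold for two different values.
\end{proof}

\begin{prop}\label{compact}
If $\pi$ is not virtually cyclic, then there is a compactly supported, constructible twisted sheaf $K$ on $\tM$ with $\MS^\infty(K)=\Lambda$ and microsheaf $\fK$.
\end{prop}

\begin{proof}
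By Lemma~\ref{local}, a sheaf with $\MS^\infty=\Lambda$ and microsheaf $\fK$ is locally an extension of a constant sheaf by a constructible one. Thus the set of points near which it is constructible is open and closed. Since $\tM$ is connected and not compact, it is enough to find such a sheaf with compact support.

The dual microsheaf $\sHom(\fK,\Q[n])$ has the opposite twist, and lies along the graph of $(x,\xi)\mapsto-\varphi(x,-\xi)$. Let $J$ be the sheaf that Proposition~\ref{plus} associates to it, and let $K^-=\sHom(J,\Q[n])$. By the local description above, $K^-$ has microsheaf $\fK$, and $K^-|_x=\bD(J|_x)$. By Proposition~\ref{plus}(iii), there is a triangle
\begin{equation}\label{R}
R\to K^+\to K^-
\end{equation}
in which $R$ is a local system.

Let $\Sigma_x\subset\tY$ be the image of the cosphere over $x\in\tX$ under the lift of $\varphi$. These compact sets depend equivariantly on $x$, and $K^\pm$ and $J$ are locally constant at $(x,y)$ if $y\notin\Sigma_x$. Fix $y_0\in\tY$. Letting $x$ tend to an end $e$, let $d(e)$ and $d'(e)$ be the top degrees of the stalks of $K^+$ and $J$ at $(x,y_0)$. By Proposition~\ref{plus}(i), $d$ and $d'$ are locally constant functions from $\mathcal E$ to $\Z\cup\{-\infty\}$. If $x$ is far away, we can move $y_0$ to $\gamma y_0$, or to any point of a compact fundamental domain, without meeting $\Sigma_x$. Hence, $d(\gamma e)=d(e)\pm\mu(\gamma)$, and similarly for $d'$.

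Suppose that $d$ takes the value $-\infty$. Then it does so everywhere by Lemma~\ref{ends}, and $K^+$ has compact support. Similarly, if $d'$ takes the value $-\infty$, then $K^-$ has compact support. So assume that both functions are finite. Since $\mathcal E$ is compact, $\mu=0$. By Lemma~\ref{ends}, $d$ and $d'$ are constant. We claim that
\begin{equation}\label{gap}
d+d'+n\leq 2-n.
\end{equation}

To see this, choose a minimizing geodesic line $c\colon\R\to\tX$. Since $\pi$ acts cocompactly on both $\tX$ and $\tY$, the closed sets
$$T=\bigcup_{s\geq a}\Sigma_{c(s)}\quad\mbox{and}\quad T'=\bigcup_{s\leq-a}\Sigma_{c(s)}$$
are disjoint for large $a$. Let $\mathcal G$ be the pullback of $K^+$ to $[a,\infty)\times\tY$ along $c$, and let $r$ be the projection to $\tY$. Define
$$A=K^+|_{c(a)},\qquad C=r_!\mathcal G,\qquad P=r_*\mathcal G,\qquad V=\operatorname{cone}(C\to P).$$
Over any compact subset of $\tY$, the sheaf $\mathcal G$ is locally constant for large $s$. Hence, $V$ is a local system with top degree $d$. Over $\tY\smallsetminus T$, the sheaf $\mathcal G$ is locally constant for all $s$. Hence, $C$ is supported on $T$, and the maps $A\leftarrow P\to V$ are isomorphisms outside $T$. Define $A'$, $C'$, $P'$ and $V'$ in the same way, using $J$ and the ray $(-\infty,-a]$.

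Write $\langle B,B'\rangle=\Gamma_c(\tY;B\otimes B')$. By Proposition~\ref{plus}(ii) and base change, $\langle A,V'\rangle=\langle C,V'\rangle=0$. Since $A'$, $P'$ and $V'$ agree near $T$, we also have $\langle C,A'\rangle=\langle C,P'\rangle=0$. The same holds with the primed and unprimed sheaves exchanged. Therefore,
$$\langle P,A'\rangle=\langle V,A'\rangle=0,\qquad \langle A,P'\rangle=\langle A,V'\rangle=0,\qquad\langle P,P'\rangle=\langle V,V'\rangle.$$
The fibers of $P\to A$ and $P'\to A'$ have disjoint supports, so there is a triangle
$$\langle P,P'\rangle\to\langle P,A'\rangle\oplus\langle A,P'\rangle\to\langle A,A'\rangle.$$
Hence, $\langle V,V'\rangle=\langle A,A'\rangle[-1]$. The dual of $\langle A,A'\rangle$ is $\Hom(K^+|_{c(a)},K^-|_{c(-a)})$. So Proposition~\ref{plus}(iii) implies that $\langle V,V'\rangle$ lies in degrees $\leq2-n$. On the other hand, $\tY$ is simply connected, so the top cohomology sheaf of $V\otimes V'$ is constant and non-zero. Thus $\langle V,V'\rangle$ is non-zero in degree $d+d'+n$. This proves \eqref{gap}.

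Outside a compact subset of $\tM$, the sheaf $K^+$ lies in degrees $\leq d$, while $K^-$ lies in degrees $\geq-d'-n$. By \eqref{gap}, $-d'-n\geq d+n-2>d$. Since $\mu=0$, the truncation $\tau_{\leq d}R$ is a well-defined local system on $\tM$. By \eqref{R}, the map $\tau_{\leq d}R\to K^+$ is an isomorphism outside a compact set. Let $K$ be its cone.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{quant}]
Regard the sheaf $K$ of Proposition~\ref{compact} as a kernel on $\tX\times\tY$. Its support is proper over both factors. Since $K$ is constructible and both components of every covector in $\Lambda$ are non-zero, the right adjoint of convolution with $K$ is convolution with a dual kernel \cite[Proposition 5.4.14]{ks}. By \cite[Theorem 7.2.1]{ks}, the unit and counit are microlocal isomorphisms away from the zero section. Hence, when they are evaluated on skyscraper sheaves, their cones are compactly supported local systems. These vanish, because $\tX$ and $\tY$ are connected and not compact. Therefore, $K$ is an invertible kernel.

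Next, we remove the twist. The image $N$ of $\Q_{\tX}$ is a twisted local system on $\tY$ with perfect stalks, and $\Hom(N,N)=H^*(\tX;\Q)$. Let $i\leq j$ be the lowest and highest degrees of $N$. Since $\tY$ is simply connected, the cohomology of $\Hom(N,N)$ in degree $i-j$ is the space of linear maps from $H^j(N)_y$ to $H^i(N)_y$, for any $y$. Hence, $i=j$ and $N$ has rank one. Since $N$ is equivariant, $K\otimes N^{-1}$ is an untwisted sheaf on $\tM$.

Its pushforward to $X\times Y$, which we again call $K$, is constructible, simple along $\Lambda$, and invertible. For open $U\subset X$, convolution with $K$ in the second variable is an equivalence from sheaves on $U\times X$ to sheaves on $U\times Y$. It takes the constant sheaf on the diagonal to $K|_{U\times Y}$. This shows that the first map in \eqref{units} is an isomorphism, and the second follows by symmetry.
\end{proof}

\section{Self-dual sheaves}

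In this section, we calculate the $L$-class of $\mhom(K,K)$. When $K$ is an ordinary local system, our formula is a case of the twisted signature formula of Atiyah and Meyer \cite{at,me}.

A constructible sheaf $\cM$ on a subanalytic set $Z$ is {\bf self-dual of dimension $m$} if it has a graded symmetric perfect pairing $\cM\otimes\cM\to\omega_Z[-m]$. By \cite{wo}, the Witt groups of constructible sheaves form a homology theory on compact polyhedral pairs. These are the homotopy groups of the $L$-spectrum of the category of constructible sheaves \cite{nine}. Hence, by assembly \cite{ww}, this spectrum is naturally equivalent to $Z_+\wedge\bL(\Q)$ for compact $Z$, and passing to an open subset gives the relative theory. The group $\pi_i\bL(\Q)\otimes\Q$ is $\Q$ if $4\mid i$, detected by the signature, and is zero otherwise. Thus $\cM$ has an {\bf $L$-class}
$$L_*(\cM)\in\bigoplus_kH^{BM}_{m-4k}(Z;\Q),$$
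which is the class of Cappell and Shaneson \cite{cs}. It commutes with proper pushforward and with restriction to open sets, and it vanishes if $\cM$ has a Lagrangian subobject. For the constant sheaf on an oriented manifold $Z$, it is $L(TZ)\cap[Z]$, where $L(TZ)$ is the Hirzebruch class.

We will need the following map from $K$-theory to $L$-theory.

\begin{lemma}\label{KL}
Let $\cC$ be a small stable $\infty$-category, and let $\cD$ be one with a duality $\bD$. Let $b\colon\cC^{op}\times\cC\to\cD$ be exact in each variable, with a coherently symmetric equivalence $\bD b(F,G)\simeq b(G,F)$. Then there is a map of spectra $\bK(\cC)\to\bL(\cD)$, natural in $(\cC,\cD,b)$, which takes the class of $F$ to the class of $b(F,F)$.
\end{lemma}

\begin{proof}
Let $N\cC=\cC^{op}\otimes\cC$, with the duality which exchanges the factors. Then $b$ is a duality-preserving functor $N\cC\to\cD$, so it is enough to map $\bK(\cC)$ to $\bL(N\cC)$. The assignment $F\mapsto F\otimes F$ is a natural map from the space of objects of $\cC$ to the space of self-dual objects of $N\cC$, and hence to $\Omega^\infty\bL(N\cC)$.

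Suppose that $\cC$ has a semi-orthogonal decomposition into $\mathcal A$ and $\mathcal B$, with $\Hom(\mathcal A,\mathcal B)=0$. Then $\mathcal B^{op}\otimes\mathcal A\subset N\cC$ is isotropic. Its orthogonal complement is generated by $\cC^{op}\otimes\mathcal A$ and $\mathcal B^{op}\otimes\cC$, so its reduction is $N\mathcal A\times N\mathcal B$. Since $L$-theory is invariant under isotropic reduction \cite[Section 3.2]{nine}, the functor $\cC\mapsto\bL(N\cC)$ is additive. The claim now follows from the universal property of $K$-theory \cite{bgt,hls}.
\end{proof}

Let $M$ be a closed, oriented analytic manifold of even dimension $m$. For constructible $F$ and $G$, there is a natural perfect pairing
\begin{equation}\label{pairing}
\mhom(F,G)\otimes\mhom(G,F)\to\omega_{T^*M}[-m];
\end{equation}
see \cite[Section 8.4]{ks}. It is obtained by microlocalizing, along the diagonal, the evaluation pairing between $G\boxtimes\bD F$ and the flip of $F\boxtimes\bD G$. In particular, it is graded symmetric. Since $2$ is invertible, averaging with its transpose makes it coherently symmetric. For constant sheaves it is the pairing $(f,g)\mapsto\operatorname{str}(fg)$, where $\operatorname{str}$ is the supertrace.

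Let $\Lambda\subset S^*M$ be as in Lemma~\ref{local}, and let $\Gamma\subset T^*M$ be the union of the zero section and the cone over $\Lambda$. If $K$ is constructible and $\MS(K)\subset\Gamma$, then $\mhom(K,K)$ is a self-dual sheaf of dimension $m$ on $\Gamma$. The {\bf characteristic cycle} $\CC(K)\in H^{BM}_m(\Gamma;\Q)$ is the composition
\begin{equation}\label{CC}
\Q_\Gamma\to\mhom(K,K)\to\omega_\Gamma[-m]
\end{equation}
of the unit and the trace \cite[Section 9.4]{ks}. It is local and additive, and $\CC(\Q_M)=[M]$.

\begin{theorem}\label{signature}
With this notation, $L_*(\mhom(K,K))=L(TM)\cap\CC(K)$ in $H^{BM}_*(\Gamma;\Q)$.
\end{theorem}

\begin{proof}
Let $\Omega\subset T^*M$ be open, subanalytic and relatively compact. Let $\cC(\Omega)$ be the Verdier quotient of the category of constructible sheaves $F$ on $M$ with $\MS(F)\cap\Omega\subset\Gamma$ by those with $\MS(F)\cap\Omega=\emptyset$. Similarly, let $\cD(\Omega)$ be the category of constructible sheaves on $T^*M$ whose support meets $\Omega$ inside $\Gamma$, modulo those which vanish on $\Omega$. The functor $\mhom$ and the pairing \eqref{pairing} descend to these quotients. Let $\cK$ and $\cL$ be the sheafifications of $\bK(\cC(\Omega))\otimes\Q$ and $\bL(\cD(\Omega))\otimes\Q$. They are sheaves on $\Gamma$, and $\cL=\bigoplus_k\omega_\Gamma[4k-m]$. By Lemma~\ref{KL}, we obtain maps
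$$\sigma_k\colon\cK\to\omega_\Gamma[4k-m]$$
which take the section defined by $K$ to the components of $L_*(\mhom(K,K))$.

Since $\cK$ lies in degrees $\leq0$ and $\omega_\Gamma[-m]$ lies in degrees $\geq0$, the characteristic cycle also defines a map $\CC\colon\cK\to\omega_\Gamma[-m]$. Let $L_k\in H^{4k}(M;\Q)$ be the components of $L(TM)$. We will show that
$$\theta_k=\sigma_k-L_k\cap\CC$$
is zero for every $k$.

First, we describe $\cK$. Let $i\colon M\to\Gamma$ and $j\colon\Lambda\times(0,\infty)\to\Gamma$ be the inclusions, and let $\cK_0$ be the constant sheaf on $M$ with stalk $\bK(\Q)\otimes\Q$. Constant sheaves define a map $i_*\cK_0\to\cK$. We claim that
\begin{equation}\label{Kseq}
i_*\cK_0\to\cK\to j_*j^*\cK
\end{equation}
is a triangle, and that $j^*\cK$ is locally constant.

At a point $p$ off the zero section, morphisms in the stalk of $\cC$ are given by $\mhom_p$ \cite[Theorem 6.1.2]{ks}; the cut-off functors in the proof of that theorem preserve constructibility when the cones are subanalytic. Hence, tensoring with a simple sheaf identifies the stalks of $\cC$ near $p$ with $\Perf(\Q)$, and $j^*\cK$ is locally constant. At a point $x$ of the zero section, the stalk of $\cC$ consists of the germs with microsupport in $\Gamma$. By Lemma~\ref{local}, it is generated by $\Q$ and $E_1,\dots,E_r$, where $\Hom(E_l,\Q)=0$, $\Hom(E_l,E_l)=\Q$, and $\Hom(E_l,E_{l'})=0$ for $l\neq l'$. By additivity, its $K$-theory is a sum of $r+1$ copies of $\bK(\Q)$. The last $r$ copies map isomorphically to the stalk of $j_*j^*\cK$. This proves the claim.

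Next, we restrict $\theta_k$ to $i_*\cK_0$. By the naturality in Lemma~\ref{KL}, the restriction of $\sigma_k$ factors through the map $\bK(\Q)\to\bL(\Q)$ given by $V\mapsto\End(V)$. On $\pi_0$, this takes $V$ to the signature of the supertrace form, which is $\chi(V)$. On the higher homotopy groups it is rationally zero, because $K_{4l}(\Q)$ is torsion for $l>0$ by Borel's theorem \cite{bo}. A map of rational spectra is determined by its effect on homotopy groups. Therefore, the restriction of $\sigma_k$ is the Euler characteristic $\cK_0\to\Q_M$, followed by the class $L_k\cap[M]$ of the self-dual sheaf $\Q_M$. The same is true of $L_k\cap\CC$. Hence, $\theta_k$ vanishes on $i_*\cK_0$, and by \eqref{Kseq} it factors through $j_*j^*\cK$.

Finally, $j$ extends to a proper map $q\colon\Lambda\times[0,\infty)\to\Gamma$, and $j_*j^*\cK=q_*\mathcal V$, where $\mathcal V$ is a local system pulled back from $\Lambda$. Since $[0,\infty)$ has no compactly supported cohomology,
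$$\Hom(q_*\mathcal V,\omega_\Gamma)=\Gamma_c(\Lambda\times[0,\infty);\mathcal V)^*=0.$$
Hence, $\theta_k=0$.
\end{proof}

\section{Glued manifolds of quantizable transformations}

In this section, we combine the two preceding sections. The isomorphisms \eqref{units} tell us how the $L$-class of $\mhom(K,K)$ pushes forward to $X$ and to $Y$, and Theorem~\ref{signature} allows us to compare the two answers. All cohomology has rational coefficients.

\begin{prop}\label{glue}
Assume that $n\geq2$ and that $\varphi$ has a sheaf quantization $K$. Then there is a ring homomorphism $\rho\colon H^*(X)\to H^*(W)$ whose image contains the Pontryagin classes of $W$. In particular, every Pontryagin number of $W$ vanishes.
\end{prop}

\begin{proof}
Identify $S^*X$, $S^*Y$ and $\Lambda$ with a single manifold $S$. By \eqref{units}, the maps of algebras
$$C^*(X)\to\End(K)\leftarrow C^*(Y)$$
are quasi-isomorphisms. Since $K$ is simple, microlocalization gives a map of algebras $\End(K)\to C^*(S)$, whose compositions with these two maps are the pullbacks to $S$. Taking homotopy fiber products, we obtain a map of algebras
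$$C^*(X)\simeq C^*(X)\times_{\End(K)}C^*(Y)\longrightarrow C^*(X)\times_{C^*(S)}C^*(Y)\simeq C^*(W).$$
Let $\rho$ be the induced map on cohomology. Concretely, given a cocycle $\alpha$ on $X$, there is a cocycle $\alpha'$ on $Y$ and a homotopy $h$ between their images in $\End(K)$; the class $\rho(\alpha)$ is obtained by gluing $\alpha$ and $\alpha'$ using $h|_S$. The map $\alpha\mapsto\alpha'$ is an isomorphism from $H^*(X)$ to $H^*(Y)$. We claim that
\begin{equation}\label{vanish}
\big\langle\rho(\alpha)\,L(TW),[W]\big\rangle=0\quad\mbox{for all }\alpha\in H^*(X).
\end{equation}

Let $\cM=\mhom(K,K)$. Compactify $\Gamma$ radially to a space $\overline\Gamma$ with boundary $S$, and let
$$Z_X=\overline\Gamma\cup_SD^*X,\qquad Z_Y=\overline\Gamma\cup_SD^*Y,\qquad\Theta=Z_X\cup Z_Y\supset W.$$
Near $S$, the sheaf $\cM$ is the constant sheaf, and its pairing is a positive multiple of an orientation. So $\cM$ extends by constant sheaves to self-dual sheaves $\cM_X$ on $Z_X$ and $\cM_Y$ on $Z_Y$. The three pieces of $\Theta$ are null-cobordisms of the same self-dual sheaf on $S$. Hence,
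\begin{equation}\label{additive}
L_*(\cM_X)-L_*(\cM_Y)=\pm L(TW)\cap[W]\quad\mbox{in }H_*(\Theta).
\end{equation}

Consider the projection $f\colon Z_X\to X$. The pushforward of $\cM$ from $\overline\Gamma$ to $M$ is $\sHom(K,K)$. So by \eqref{units} and the Mayer--Vietoris and Gysin sequences, $f_*\cM_X$ is an extension of $\Q_X[-n]$ by $\Q_X$. The pairing restricts on $\Q_X$ to an element of $H^{-n}(X)=0$, and so $\Q_X$ is a Lagrangian subobject. Therefore, $L_*(\cM_X)$ pairs to zero with every class pulled back from $X$. Similarly, $L_*(\cM_Y)$ pairs to zero with every class pulled back from $Y$.

We extend $\rho(\alpha)$ to $\Theta$ in two ways. Let $a_X$ be the class given by the pullback of $\alpha$ on $Z_X$ and by $\alpha'$ on $D^*Y$. Let $a_Y$ be the class given by $\alpha$ on $D^*X$ and by the pullback of $\alpha'$ on $Z_Y$. In both cases, we glue using $h|_S$. Then $a_X-a_Y$ is the image of the class
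$$\beta=(p_X^*\alpha-p_Y^*\alpha',\,h|_S)\in H^*(\overline\Gamma,S)=H_c^*(\Gamma).$$
By the preceding paragraph, $\langle a_X,L_*(\cM_X)\rangle=\langle a_Y,L_*(\cM_Y)\rangle=0$. Hence, by \eqref{additive} and Theorem~\ref{signature},
$$\pm\big\langle\rho(\alpha)\,L(TW),[W]\big\rangle=\big\langle\beta,L_*(\cM)\big\rangle=\big\langle\beta\,L(TM),\CC(K)\big\rangle.$$
Now $\Gamma_c(\Gamma;\cM)$ is the fiber of $\End(K)\to C^*(S)$, and $h$ is a null-homotopy of the image of $\beta$ in this fiber. Thus the unit $\Q_\Gamma\to\cM$ takes $\beta$, and therefore also $\beta\,L(TM)$, to zero in $H_c^*(\Gamma;\cM)$. By \eqref{CC}, the last pairing vanishes. This proves \eqref{vanish}.

The restriction of $\rho(\alpha)$ to $D^*X$ is $\alpha$. Moreover, $H^*(W,D^*X)=H^*(D^*Y,S)=u\,H^*(Y)$, where $u$ is the Thom class. Hence, we may write
$$L(TW)=\rho(\kappa)+u\lambda\quad\mbox{for some }\kappa\in H^*(X)\mbox{ and }\lambda\in H^*(Y).$$
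Since $H^{2n}(X)=0$, the class $\rho(\alpha)\rho(\kappa)=\rho(\alpha\kappa)$ pairs to zero with $[W]$. So \eqref{vanish} says that $\langle\alpha'\lambda,[Y]\rangle=0$ for all $\alpha'\in H^*(Y)$. By Poincar\'e duality, $\lambda=0$.

Thus the components of $L(TW)$ lie in the image of $\rho$. Since the rational Pontryagin classes are polynomials in these components, they also lie in the image of $\rho$. Finally, this image is zero in degree $2n$, and so the Pontryagin numbers of $W$ vanish.
\end{proof}

\end{document}
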